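\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\lotimes}{\otimes^{\mathbb{L}}}
\newcommand{\rK}{\widetilde{K}}
\newcommand{\gen}[2]{\langle #1\rangle_{#2}}
\newcommand{\Gen}[2]{\overline{\langle #1\rangle}_{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\can}{can}
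\DeclareMathOperator{\Br}{Bar}

\begin{document}

\title{Orlov's Dimension Conjecture in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bounded derived category of a smooth variety $X$ over a field of positive characteristic has dimension $\dim X$, in the sense of Rouquier. This was conjectured by Orlov. When the field is perfect we also prove that the diagonal dimension of $X$ is at most $\dim X+1$. The proofs use d\'evissage in algebraic $K$-theory, topological Hochschild homology, and a surface of Mumford carrying a global $1$-form which is not closed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cat T$ be a triangulated category and $G$ an object of $\cat T$. Denote by $\gen{G}{d+1}$ the class of objects that can be built from $G$ using shifts, finite sums, direct summands and at most $d$ cones. Rouquier defines the \emph{dimension} of $\cat T$ to be the least $d$ for which $\cat T=\gen{G}{d+1}$ for some $G$ \cite{Rouquier}. When $\cat T$ has coproducts, allowing arbitrary sums gives a larger class $\Gen{G}{d+1}$.

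The existence of generators is a local matter. Rouquier's cocovering theorem \cite[Theorem 5.15]{Rouquier} glues compact generators, and Murfet \cite{Murfet} does the same for $\alpha$-compact generators. The basic example is the unbounded derived category $\D(X)$ of quasi-coherent sheaves, with the cocovering given by an affine open cover. It is natural to ask whether the number of cones is local as well. For a smooth affine variety $U$ the category $\D^b(\coh U)$ has dimension $\dim U$, and Orlov conjectured that the same equality holds for every smooth quasi-projective scheme \cite[Conjecture 10]{Orlov}.

This article proves the conjecture in positive characteristic. By a \emph{variety} we mean a separated scheme of finite type and pure dimension over a field.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth variety of dimension $n$ over a field of characteristic $p>0$. Then $\D^b(\coh X)$ has dimension $n$. If $n\ge2$ there is moreover a perfect complex $G$ with $\D(X)=\Gen{G}{n+1}$.
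\end{theorem}

There is no condition on $p$, and $X$ need not be proper, liftable or Frobenius split. For completeness, Appendix \ref{app:zero} records the changes needed in characteristic zero, so that the conjecture holds over every field.

The usual way to bound the dimension is to resolve the diagonal. The \emph{diagonal dimension} of $X$ is the least $d$ such that $\cat O_\Delta\in\gen{F\boxtimes G}{d+1}$ for some perfect complexes $F,G$ on $X$ \cite{BF}. Our method applies to this invariant too.

\begin{theorem}\label{thm:diagonal}
A smooth variety of dimension $n$ over a perfect field of characteristic $p>0$ has diagonal dimension at most $n+1$.
\end{theorem}

One cannot replace $n+1$ by $n$, since projective curves of positive genus have diagonal dimension $2$ \cite{OlanderDiag}.

Rouquier proved that $n\le\dim\D^b(\coh X)\le 2n$ for smooth quasi-projective $X$ \cite[7.9, 7.17]{Rouquier}. The conjectured value has since been obtained in special cases. These include curves \cite{Orlov}, certain varieties with tilting bundles \cite{BF}, certain blow-ups \cite{Pirozhkov}, quasi-affine schemes \cite{OlanderQA}, varieties accessible through mirror symmetry \cite{BC}, and toric varieties \cite{FH,HHL}. The closest general result is due to Olander \cite{OlanderAmple}: $n$ cones suffice if one may use all the powers of an ample line bundle. The powers required depend on the object being built, and the difficulty is to make do with finitely many generators.

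Here is the idea of the proof. The identity of the diagonal defines a class $x\in\HH_{n+1}(X;\omega_X^{-1}[1])$. An object which needs more than $n$ cones, for every generator, allows us to detect $x$ in the Hochschild homology of a von Neumann regular ring. By d\'evissage, classes coming from the $K$-theory of a square-zero extension cannot be detected in this way. We would therefore like to lift $x$ to $K$-theory.

In characteristic $p$ this meets two obstructions. The class must lift to topological Hochschild homology, and the lift must be compatible with the cyclotomic Frobenius. We remove both by multiplying $X$ by one of Mumford's pathological surfaces. Its topological Hochschild homology has a summand killed by the B\"okstedt element. Using this summand every Hochschild class lifts, and the Frobenius vanishes on the lift.

This $K$-theoretic form of the problem \emph{is} local, because the Neeman--Thomason localisation theorem, which underlies the cocovering theorem, provides Mayer--Vietoris sequences. Section \ref{sec:class} treats the class $x$, and the theorems are deduced in Section \ref{sec:proof}. The surface is discussed in Appendix \ref{app:surface}.

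Complexes are graded cohomologically, and $\HH_q=H^{-q}$. A \emph{pair} $(R,M)$ is a small dg category $R$ over the base field $k$, for instance a dg algebra, together with a bimodule $M$. We write $\perf R$ for a small dg category of cofibrant perfect right modules, and extend $M$ to it. We write $R\oplus M[-1]$ for the trivial square-zero extension. All $K$-theory is nonconnective, and for a $k$-scheme $Y$ we set
\[
\rK(R;M)=\fib\big(K(R\oplus M[-1])\to K(R)\big),\qquad
\rK^Y(R;M)=\rK(\perf Y\otimes R;\,\perf Y\otimes M).
\]
Unadorned tensor products, and Hochschild homology, are taken over $k$.

\section{The Fundamental Class}\label{sec:class}

In this section $k$ is algebraically closed of characteristic $p$, and $X$ is a smooth variety of dimension $n\ge2$. Choose a compact generator $G_0$ of $\D(X)$ \cite[Theorem 3.1.1]{BV} and a cofibrant dg algebra $A$ quasi-isomorphic to $\RHom(G_0,G_0)$. Since $G_0^\vee$ is also a generator, the derived categories of left and of right $A$-modules are both equivalent to $\D(X)$. Let $M$ be a cofibrant $A$-bimodule representing $\RHom(G_0,G_0\otimes\omega_X^{-1})[1]$.

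The generator $G_0\boxtimes G_0^\vee$ identifies $\D(X\times X)$ with $\D(A^e)$, and $\cat O_\Delta$ with $A$. Thus $A$ is a compact bimodule. The formula $\Delta^!=\omega_X^{-1}[-n]\otimes\Delta^*$ shows that $\RHom_{A^e}(A,A^e)\cong M[-n-1]$. Hence for all bimodules $N$ there is a natural isomorphism
\begin{equation}\label{eq:duality}
\RHom_{A^e}(A,N)[n+1]\cong M\otimes_{A^e}N .
\end{equation}
The \emph{fundamental class} $x\in\HH_{n+1}(A;M)$ is the class corresponding to the identity of $A$.

Put $\cat C=\perf A$, chosen closed under the quasi-equivalence $-\otimes_AM$. Let $(\tau\cat C,\tau M)$ be the pair obtained by applying the truncation $\tau^{\le0}$ to all the complexes $\cat C(P,P')$ and $M(P,P')$. Call a pair $(R,W)$ \emph{von Neumann regular} if $R$ is equivalent to the category of finitely generated projective modules over a von Neumann regular $k$-algebra, and $W$ is concentrated in degree zero.

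\begin{proposition}\label{prop:key}
The class $x\in\HH_{n+1}(\cat C;M)$ is the image of a class $x^+\in\HH_{n+1}(\tau\cat C;\tau M)$ which is sent to zero by every morphism from $(\tau\cat C,\tau M)$ to a von Neumann regular pair.
\end{proposition}

The proof takes four lemmas. We begin by recalling two results of Burklund and Levy \cite[Theorems 1.3 and 1.6]{BL}, which rest on Quillen's d\'evissage and Barwick's theorem of the heart.

\begin{theorem}[Burklund--Levy]\label{thm:BL}
Let $\cat A$ be a small idempotent complete stable $\infty$-category with a bounded $t$-structure.
\begin{itemize}
\item[(1)] Let $\cat A\to\cat B$ be an exact functor to a small idempotent complete stable $\infty$-category. Suppose that its image generates $\cat B$, and that it induces equivalences on mapping spaces between objects of the heart. Then $\cat B$ has a bounded $t$-structure, and $K_q(\cat A)\cong K_q(\cat B)$ for $q\ge0$.
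\item[(2)] $K_q(\cat A)\cong K_q(\cat A[t_1,\ldots,t_m])$ for $q\ge m-1$.
\end{itemize}
\end{theorem}

The first lemma is a cyclic invariance property, of a kind familiar for Nil groups; compare \cite{DKR}.

\begin{lemma}\label{lem:cyclic}
Let $R\to S$ be a dg functor and $Q$ an $S$-$R$-bimodule, regarded also as an $R$-bimodule. Then $\rK(R;Q)\simeq\rK(S;Q\lotimes_RS)$.
\end{lemma}

\begin{proof}
We use the notation of dg algebras. For dg categories the idempotents below become sets of objects. Assume $Q$ cofibrant, let $T=\left(\begin{smallmatrix}R&S\\0&S\end{smallmatrix}\right)$, and let $e,f$ be the idempotents with $eTe=R$ and $fTf=S$. Put
\[
P=Tf\otimes_SQ\otimes_ReT,\qquad T'=T\oplus P[-1].
\]
Then $ePe=Q$ and $fPf=Q\otimes_RS$.

Induction from $T$ to $T'$ sends $fT$ to $fT'$. If a right $T$-module $F$ is right orthogonal to $fT$, then $Ff\simeq0$ and so $F\lotimes_TP\simeq0$. Hence $F\to F\lotimes_TT'$ is a quasi-isomorphism, and $F\lotimes_TT'$ is right orthogonal to $fT'$. It follows that the induced functor from $\D(T)/\langle fT\rangle$ to $\D(T')/\langle fT'\rangle$ is fully faithful, where the brackets denote localising subcategories. It preserves coproducts and sends a compact generator to a compact generator, so it is an equivalence.

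Comparing localisation sequences gives $\rK(S;fPf)\simeq\rK(T;P)$. The same argument with left modules and $e$ gives $\rK(R;ePe)\simeq\rK(T;P)$.
\end{proof}

\begin{lemma}\label{lem:vanishing}
Let $(R,N)$ be a pair such that $\perf R$ has a bounded $t$-structure, and $H^iN(P,P')=0$ for $i<0$ and all $P,P'$ in the heart. If $Y$ is a smooth surface then $\rK^Y_q(R;N)=0$ for $q\ge1$.
\end{lemma}

\begin{proof}
Let $C=k[t_1,t_2]$. For every $r\ge0$, Theorem \ref{thm:BL}(1) applies to $\perf R\to\perf(R\oplus N^{\oplus r}[-1])$. Applying part (2) to both categories, we obtain
\[
\rK_q(C\otimes R;\,C^{\oplus r}\otimes N)=0\qquad(q\ge1).
\]
Let $C\to C'$ be \'etale. By Lazard's theorem $C'$ is a filtered colimit of finite free $C$-modules. As $K$-theory commutes with filtered colimits, $\rK_q(C\otimes R;C'\otimes N)=0$ for $q\ge1$. By Lemma \ref{lem:cyclic} this group is
\[
\rK_q\big(C'\otimes R;\,(C'\otimes_CC')\otimes N\big).
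\]
The $C'$-bimodule $C'$ is a summand of $C'\otimes_CC'$, so the lemma holds for $Y=\Spec C'$.

In general $Y$ has a finite cover by affine opens which are \'etale over $\Spec C$, and their intersections are of the same kind. By Mayer--Vietoris, $\rK^Y(R;N)$ is a finite homotopy limit of spectra with no homotopy in degrees $\ge1$. It therefore has none itself.
\end{proof}

The next proof uses the bounded $t$-structure on a category of acyclic complexes, an idea taken from Neeman \cite{Neeman} and Ramzi--Sosnilo--Winges \cite{RSW}.

\begin{lemma}\label{lem:lifting}
For a smooth surface $Y$ and $q\ge2$, the map $\rK^Y_q(\tau\cat C;\tau M)\to\rK^Y_q(\cat C;M)$ is surjective.
\end{lemma}

\begin{proof}
The category $\D(\tau\cat C)$ has a standard $t$-structure, whose heart consists of the modules over $H^0\cat C$. Since $H^0\cat C$ is triangulated, its finitely presented modules form an abelian subcategory closed under extensions. Let $\cat N\subseteq\D(\tau\cat C)$ consist of the objects with bounded and finitely presented cohomology. This is a thick subcategory with a bounded $t$-structure.

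For $P\in\cat C$ consider the $\tau\cat C$-modules $H_P=\cat C(-,P)$ and $h_P=\tau^{\le0}H_P$. If $P\to P'\to P''$ is a cofibre sequence in $\cat C$, the total cofibre of $h_P\to h_{P'}\to h_{P''}$ is the cokernel of $H^0h_{P'}\to H^0h_{P''}$, placed in degree zero. Every finitely presented module arises in this way. Thus the objects of $\cat N$ are perfect, and are killed by extension of scalars to $\cat C$. By adjunction $H_P\in\cat N^\perp$.

On the other hand, $H_P/h_P$ is the homotopy colimit of the truncations $\tau^{[1,j]}H_P$. These have representable cohomology modules, so they lie in $\cat N$. Hence $H_P$ is the localisation of $h_P$ away from $\cat N$, and
\[
\cat N\lto\perf(\tau\cat C)\lto\cat C
\]
is a localisation sequence.

The bimodule $\tau M$ induces a $t$-exact autoequivalence $\Theta$ of $\D(\tau\cat C)$, with $\Theta h_P=h_{P\otimes_AM}$. It preserves $\cat N$ and $\cat N^\perp$. Induction to $\tau\cat C\oplus(\tau M)[-1]$, followed by restriction, is the functor $1\oplus\Theta[-1]$. So the module induced from $H_P$ is right orthogonal to all modules induced from $\cat N$, and is the localisation of the module induced from $h_P$. The morphism complex from $P'$ to $P$ in the quotient is therefore $\cat C(P',P)\oplus M(P',P)[-1]$.

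In other words, the square-zero extensions again form a localisation sequence. Tensoring with $\perf Y$ we get a fibre sequence
\[
\rK^Y(\cat N;\tau M)\lto\rK^Y(\tau\cat C;\tau M)\lto\rK^Y(\cat C;M).
\]
Since $\Theta$ is $t$-exact, Lemma \ref{lem:vanishing} shows that $\rK^Y_{q-1}(\cat N;\tau M)=0$.
\end{proof}

It remains to produce classes in $K$-theory. We use the following standard facts; see \cite{HM,NS} for the first three.
\begin{itemize}
\item[(T1)] $\THH_*(k)=k[u]$ with $u$ in degree $2$. The cyclotomic Frobenius $\varphi$ sends $u$ to a unit of $\pi_*\THH(k)^{tC_p}$.
\item[(T2)] $\THH$ is a symmetric monoidal localising invariant from dg categories over $k$ to $\THH(k)$-modules in cyclotomic spectra. We have $k\otimes_{\THH(k)}\THH\simeq\HH$, compatibly with the circle actions.
\item[(T3)] For a bounded below cyclotomic $\THH(k)$-module $T$, the spectrum $\TC(T)$ is the fibre of $\varphi^{hS^1}-\can:T^{hS^1}\to(T^{tC_p})^{hS^1}$.
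\item[(T4)] The fibre of the cyclotomic trace $K\to\TC$ is a localising invariant which is unchanged by nilpotent extensions of rings \cite{DGM,LT}. By Mayer--Vietoris it is unchanged by nilpotent thickenings of noetherian schemes.
\end{itemize}

By Lemma \ref{lem:surface} there is a smooth projective surface $Y$ for which the $\THH(k)$-module $\THH(Y)$ has a direct summand
\[
\iota:\Sigma^{-1}k\lto\THH(Y),\qquad k=\THH(k)/u .
\]
Fix $Y$ and $\iota$. The corresponding summand $\Sigma^{-1}k\otimes_{\THH(k)}k$ of $\HH(Y)$ has a basis $z\in\HH_{-1}(Y)$, $z'\in\HH_2(Y)$, where $z$ is the image of $1$. Fix also a functional $\lambda:\HH_{-1}(Y)\to k$ with $\lambda(z)=1$.

Let $(R,N)$ be any pair. In the cyclic bar construction of $R\oplus N[-1]$, the tensors with exactly one factor in $N[-1]$ form a summand. This summand is the free cyclic object on the simplicial object computing $\HH(R;N[-1])$. Consequently Connes' operator
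\[
B:\HH_{q+1}(R;N)=\HH_q(R;N[-1])\lto\HH_{q+1}(R\oplus N[-1])
\]
has a retraction $r$, natural in the pair. We define a natural map $\tr$ as the composite
\[
\rK^Y_q(R;N)\lto\HH_{-1}(Y)\otimes\HH_{q+1}(R\oplus N[-1])\xrightarrow{\ \lambda\otimes r\ }\HH_{q+1}(R;N),
\]
where the first arrow is a K\"unneth component of the Dennis trace.

\begin{lemma}\label{lem:trace}
The map $\tr:\rK^Y_q(A;M)\to\HH_{q+1}(A;M)$ is surjective for every $q$.
\end{lemma}

\begin{proof}
Let $X'$ be the split square-zero thickening of $X$ with structure sheaf $\cat O_X\oplus\omega_X^{-1}$. The pullback of $G_0$ along the affine map $X'\to X$ is a compact generator with endomorphism algebra $A\oplus M[-1]$. Put
\[
T_X=\fib\big(\THH(X')\to\THH(X)\big),\qquad T=\THH(Y)\otimes_{\THH(k)}T_X .
\]
The cyclotomic spectrum $T$ is the fibre of $\THH(Y\times X')\to\THH(Y\times X)$, and is bounded below by Mayer--Vietoris. By (T4) we have $\rK^Y(A;M)\simeq\TC(T)$.

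Let $b\in\HH_{q+1}(A;M)$, viewed as an element of $\pi_q(k\otimes_{\THH(k)}T_X)$, and let
\[
a=(\iota\otimes1)(b)\in\pi_{q-1}T .
\]
Since $u$ acts as zero on $\pi_*(k\otimes_{\THH(k)}T_X)$, we have $ua=0$. Thus $\varphi(u)\varphi(a)=0$ in $\pi_*T^{tC_p}$, and (T1) gives $\varphi(a)=0$.

Let $F=S^1_+\wedge S^{q-1}$, and let $\alpha:F\to T$ be the $S^1$-equivariant map adjoint to $a$. As $F^{hS^1}\simeq S^q$, it defines a class $\tilde a\in\pi_qT^{hS^1}$. The map $\varphi\circ\alpha$ is adjoint to $\varphi(a)$, so it is equivariantly null and $\varphi^{hS^1}(\tilde a)=0$. The circle is a finite free $C_p$-complex, so $F^{tC_p}=0$ and $\can(\tilde a)=0$. By (T3), $\tilde a$ lifts to a class
\[
\gamma\in\pi_q\TC(T)=\rK^Y_q(A;M).
\]

The Dennis trace of $\gamma$ is the image of $\tilde a$ in Hochschild homology. Since $S^q\to F$ has degree $\pm1$ on the top cell, this image is $\pm B\bar a$, where $\bar a$ is the image of $a$ in $\HH_*(Y)\otimes\HH_*(X')$. By construction $\bar a=z\otimes b+z'\otimes b'$ for some $b'$; the first coefficient is read off using the multiplication $k\otimes_{\THH(k)}k\to k$. The operator $B$ is a derivation for the K\"unneth product, so the component of $B\bar a$ in $\HH_{-1}(Y)\otimes\HH_{q+1}(X')$ is $\pm z\otimes Bb$. Hence $\tr\gamma=\pm b$.
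\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lem:trace} and Morita invariance, $x=\tr\gamma$ for some $\gamma\in\rK^Y_n(\cat C;M)$. Since $n\ge2$, Lemma \ref{lem:lifting} lifts $\gamma$ to $\gamma^+\in\rK^Y_n(\tau\cat C;\tau M)$. Put $x^+=\tr\gamma^+$, which maps to $x$.

If $(R,W)$ is von Neumann regular, the standard $t$-structure on $\perf R$ is bounded with heart $R$. Lemma \ref{lem:vanishing} gives $\rK^Y_n(R;W)=0$. So every morphism to $(R,W)$ kills $\gamma^+$, and hence kills $x^+$.
\end{proof}

\section{Proof of the Theorems}\label{sec:proof}

For classes $\cat P,\cat Q$ of objects in a triangulated category, $\cat P\star\cat Q$ denotes the class of objects $Z$ occurring in a triangle $P\to Z\to Q\to P[1]$ with $P\in\cat P$ and $Q\in\cat Q$. We need a standard approximation argument; compare \cite[Proposition 2.2.4]{BV}.

\begin{lemma}\label{lem:approx}
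Suppose that $\cat P$ consists of compact objects, and that every morphism from a compact object to an object of $\cat Q$ factors through an object of $\cat P$. Then every morphism from a compact object to an object of $\cat Q^{\star m}$ factors through an object of $\cat P^{\star m}$.
\end{lemma}

\begin{proof}
Let $c:C\to Z$ be given, with $C$ compact, and choose a triangle $Z'\to Z\to Q$ with $Z'\in\cat Q^{\star(m-1)}$ and $Q\in\cat Q$. Factor $C\to Q$ through $P\in\cat P$, and let $C'$ be the fibre of $C\to P$. Then $C'$ is compact and $C'\to Z$ lifts to $Z'$. By induction the lift factors through some $P'\in\cat P^{\star(m-1)}$. The homotopy pushout of $P'\leftarrow C'\to C$ lies in $\cat P^{\star m}$, and $c$ factors through it.
\end{proof}

\begin{proposition}\label{prop:object}
In the situation of Section \ref{sec:class}, for every $E\in\D(X)$ there is a perfect complex $G$ with $E\in\Gen{G}{n+1}$.
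\end{proposition}

\begin{proof}
Regard $E$ as a left dg $A$-module and put $V=H^*E$. Replacing $E$ by $\bigoplus_{j\in\mathbb Z}E[j]$, we may assume that all the spaces $V^j$ are isomorphic.

We may also assume that $E=V$ has zero differential. Indeed, choose a $k$-linear quasi-isomorphism $V\to E$, with cone $Z$. The dg algebra of endomorphisms of $Z$ preserving $E$ surjects onto $\End_k(E)$, with acyclic kernel $\Hom_k(V[1],Z)$. Since $A$ is cofibrant, its action extends to $Z$. The quotient module $V[1]$ is then isomorphic to $E[1]$ in $\D(A)$.

Thus we have a morphism of dg algebras $\rho:A\to\Lambda$, where $\Lambda=\End_k(V)$ is a graded algebra with zero differential. The ring $\Lambda^0=\prod_j\End_k(V^j)$ is von Neumann regular, and $\Lambda$ has a unit of degree one. Let $\Br_j=\Lambda^{\otimes(j+2)}$ be the bar resolution, and let $\Omega$ be the kernel of $\Br_n\to\Br_{n-1}$. There is a triangle of $\Lambda$-bimodules
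\begin{equation}\label{eq:bar}
\Br_{\le n}\lto\Lambda\xrightarrow{\ \xi\ }\Omega[n+1]\lto\Br_{\le n}[1].
\end{equation}

\emph{We claim that $\xi\rho=0$ in $\D(A^e)$.} Suppose not. By \eqref{eq:duality}, the class $(\xi\rho)_*x\in H^0(M\otimes_{A^e}\Omega)$ is nonzero. Choose a chain map $\mu:M\otimes_{A^e}\Omega\to k$ which does not vanish on it. Let $W=\Hom_k(\Omega,k)$, a graded $\Lambda$-bimodule. The adjoint $M\to W$ of $\mu$ defines, together with $\rho$, a morphism of pairs $(A,M)\to(\Lambda,W)$. Let $y\in\HH_{n+1}(\Lambda;W)$ be the image of $x$. By naturality the functional
\[
\theta:W\otimes_{\Lambda^e}\Br\xrightarrow{\ 1\otimes\xi\ }W\otimes_{\Lambda^e}\Omega[n+1]\xrightarrow{\ \mathrm{ev}\ }k[n+1]
\]
satisfies $\theta(y)=\mu((\xi\rho)_*x)\ne0$.

Define the \emph{weight} of a Hochschild tensor $w\otimes l_1\otimes\cdots\otimes l_j$ to be the sum of the degrees of its factors. Since $\Lambda$ and $W$ have zero differential, the Hochschild complex is the direct sum of its subcomplexes of fixed weight. The functional $\theta$ vanishes in nonzero weights. So the component $y_0$ of $y$ of weight zero is nonzero.

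Every perfect $\Lambda$-module is isomorphic in $\D(\Lambda)$ to a summand of some $\Lambda^{\oplus r}$. Indeed, such summands are closed under shifts because $\Lambda[1]\cong\Lambda$. They are closed under cones because matrices over $\Lambda^0$ have split kernels and images. It follows that the vertical inclusions in the commutative diagram
\[
\begin{array}{ccccc}
&&(\Lambda^{\le0},W^{\le0})&\lto&(\Lambda^0,W^0)\\
&&\downarrow&&\downarrow\\
(\tau\cat C,\tau M)&\lto&(\tau\perf\Lambda,\tau W)&\lto&(H^0\perf\Lambda,H^0W)
\end{array}
\]
are Morita equivalences. Here the first map in the bottom row is extension of scalars.

The class $x^+$ of Proposition \ref{prop:key} therefore yields a class $y^+\in\HH_{n+1}(\Lambda^{\le0};W^{\le0})$ which maps to $y$. By the same proposition, $y^+$ maps to zero in $\HH_{n+1}(\Lambda^0;W^0)$. But on Hochschild complexes the top arrow is exactly the projection to weight zero. Hence $y_0=0$. This contradiction proves the claim.

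By adjunction, the claim says that $\xi$ vanishes in the derived category of $A$-$\Lambda$-bimodules. So by \eqref{eq:bar}, $\Lambda$ is a summand of $\Br_{\le n}$ in that category. Moreover $\Lambda=A\lotimes_A\Lambda$ is compact there, since $A$ is compact in $\D(A^e)$.

Let $\cat Q$ be the class of bimodules $N\otimes\Lambda$ with $N\in\D(A)$, and let $\cat P$ be the subclass with $N$ perfect. Then $\Br_{\le n}\in\cat Q^{\star(n+1)}$. Every $N$ is a filtered homotopy colimit of perfect modules, so Lemma \ref{lem:approx} applies. We obtain perfect modules $P_0,\ldots,P_n$ such that $\Lambda$ is a summand of an object of
\[
\{P_0\otimes\Lambda\}\star\cdots\star\{P_n\otimes\Lambda\}.
\]
Applying $-\lotimes_\Lambda V$ exhibits $V$ as a summand of an object of $\{P_0\otimes V\}\star\cdots\star\{P_n\otimes V\}$. Each $P_j\otimes V$ is a sum of shifts of $P_j$, so we may take $G=\bigoplus_jP_j$.
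\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is \cite[7.17]{Rouquier}. For the upper bound, suppose first that $k$ is algebraically closed. The case $n=0$ is clear, and the case $n=1$ is Orlov's theorem \cite{Orlov}.

Let $n\ge2$. Suppose that for each perfect $G$ there is an object $E_G\notin\Gen{G}{n+1}$. The isomorphism classes of perfect complexes form a set, so we may form $E=\bigoplus_GE_G$. By Proposition \ref{prop:object}, $E$ lies in some $\Gen{G}{n+1}$. Then so does its summand $E_G$, which is absurd. Hence $\D(X)=\Gen{G}{n+1}$ for some perfect $G$. By Lemma \ref{lem:approx} the compact objects of $\Gen{G}{n+1}$ lie in $\gen{G}{n+1}$, so $\D^b(\coh X)=\gen{G}{n+1}$.

For general $k$, let $\pi:X_{\bar k}\to X$ be the projection and let $G$ be a generator as above on $X_{\bar k}$. It is defined over a finite extension $k'$ of $k$. Hence $\pi_*G$ is a sum of copies of a perfect complex $G'$, the direct image of a model of $G$ on $X_{k'}$. If $\pi^*E\in\Gen{G}{n+1}$ then $\pi_*\pi^*E\in\Gen{G'}{n+1}$, and $E$ is a summand of $\pi_*\pi^*E$. Both assertions follow, using Lemma \ref{lem:approx} again for the first.
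\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
For $n\le1$ the usual bound $2n$ suffices \cite{BF}. Let $n\ge2$, and suppose first that $k$ is algebraically closed.

The complexes making up $\tau\cat C$ and $\tau M$ vanish in positive degrees. So a cycle representing $x^+$ involves only tensors of bar length at most $n+1$. By \eqref{eq:duality}, the identity of the diagonal $\cat C$-bimodule factors through the truncated bar construction $\Br_{\le n+1}(\cat C)$. This has $n+2$ layers, each a sum of shifts of representable bimodules. Representable bimodules correspond to external products of perfect complexes. Lemma \ref{lem:approx} now gives $\cat O_\Delta\in\gen{F\boxtimes G}{n+2}$ for some perfect $F$ and $G$.

If $k$ is only perfect, this expression for the diagonal is defined over a finite separable extension $k'$. Push it forward along $X_{k'}\times_{k'}X_{k'}\to X\times X$. The diagonal becomes a sum of copies of $\cat O_\Delta$. Since $X_{k'}\times_{k'}X_{k'}$ is open and closed in $X_{k'}\times_kX_{k'}$, an external product becomes a summand of an external product.
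\end{proof}

\begin{corollary}
Let $Z$ be a variety over a field of characteristic $p$. Suppose that there is a proper morphism $f:X\to Z$, with $X$ a smooth variety of the same dimension, such that $\cat O_Z\to\mathbb Rf_*\cat O_X$ splits. Then $\D^b(\coh Z)$ has dimension $\dim Z$.
\end{corollary}

\begin{proof}
Lank and Olander show that such a splitting implies $\dim\D^b(\coh Z)\le\dim\D^b(\coh X)$ \cite[Theorem 1.2]{LO}. It also implies that $Z$ is reduced, so the lower bound \cite[7.17]{Rouquier} applies.
\end{proof}

\appendix

\section{Mumford's Surface}\label{app:surface}

Let $k$ be algebraically closed of characteristic $p$. We use three known results.
\begin{itemize}
\item[(a)] There is a smooth projective surface over $k$ with a global $1$-form which is not closed \cite{Mumford}. It is obtained by making a rational form such as $s\,dt$ on $\mathbb P^2$ regular on a separable cover.
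\item[(b)] If $Y$ is smooth and proper of dimension at most $p$, the spectral sequence $H^i(Y,\Omega^j_Y)\Rightarrow\HH_{j-i}(Y)$ degenerates \cite{AV}.
\item[(c)] If $Y$ is smooth and proper and $\THH_*(Y)$ is free over $k[u]$, the spectral sequence from Hochschild to periodic cyclic homology degenerates \cite[\S4]{Mathew}. In particular $B=0$ on $\HH_*(Y)$.
\end{itemize}

\begin{lemma}\label{lem:surface}
If $Y$ is a surface as in \textup{(a)}, then $\Sigma^{-1}k$ is a direct summand of the $\THH(k)$-module $\THH(Y)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a global $1$-form with $d\eta\ne0$. By (b) it lifts to $\HH_1(Y)$, and $B$ sends the lift to $d\eta\in H^0(Y,\Omega^2_Y)=\HH_2(Y)$. By (c), $\THH_*(Y)$ is not free.

The dg category $\perf Y$ is smooth, proper and equivalent to its opposite. So by (T2), $\THH(Y)$ is a perfect and self-dual $\THH(k)$-module. As $k[u]$ is a graded principal ideal domain, $\THH(Y)$ is a finite sum of shifts of $\THH(k)$ and of modules $\Sigma^i\THH(k)/u^m$ with $m\ge1$. At least one summand of the second kind occurs.

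Such a summand contributes to $\HH_*(Y)$ in degrees $i$ and $i+2m+1$. But $\HH_*(Y)$ is concentrated in degrees $[-2,2]$. Hence $m=1$ and $i\in\{-2,-1\}$. The dual of $\Sigma^{-2}k$ is $\Sigma^{-1}k$, so by self-duality the value $i=-1$ occurs.
\end{proof}

\section{Characteristic Zero}\label{app:zero}

The conclusion of Theorem \ref{thm:main} also holds over a field $L$ of characteristic zero. Here no auxiliary surface is needed.

First let $\cat X$ be a smooth variety of dimension $d$ over $\Q$. We claim that there is a perfect complex $G$ on $\cat X$ with
\begin{equation}\label{eq:rational}
\D(\cat X_L)=\Gen{G_L}{d+1}.
\end{equation}
We may assume $d\ge1$. Repeat Section \ref{sec:class} with $k=\Q$, with rational $K$-theory, and without $Y$. The Dennis trace followed by $r$ now gives $\tr:\rK_q(R;N)\to\HH_q(R;N)$. By Theorem \ref{thm:BL}(1), Lemma \ref{lem:vanishing} holds for $q\ge0$, and so Lemma \ref{lem:lifting} holds for $q\ge1$.

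By Goodwillie's theorem \cite{Goodwillie} and Mayer--Vietoris, the relative $K$-theory of a nilpotent thickening of $\cat X$ is its relative negative cyclic homology; see also \cite{LT}. Every class of the form $Bb$ lifts to negative cyclic homology, so $\tr$ is surjective for $(A,M)$. Proposition \ref{prop:key} follows.

In Proposition \ref{prop:object} take $E\in\D(A\otimes L)$ and $\Lambda=\End_L(V)$, keeping all other constructions over $\Q$. The modules $P_j$ are then perfect over $A$, and $-\lotimes_\Lambda V$ takes values in $\D(A\otimes L)$. The direct sum argument in the proof of Theorem \ref{thm:main} gives \eqref{eq:rational}.

Now let $X$ be a smooth variety of dimension $n$ over $L$. Choose a smooth connected affine $\Q$-scheme $S$, with function field $L_0\subseteq L$, and a smooth separated family $\cat X\to S$ of finite type and relative dimension $n$ with $X=\cat X\times_S\Spec L$. Put $e=\dim S$. Choose $G$ as in \eqref{eq:rational}, with $d=n+e$, and let $G_X$ be its pullback to $X$.

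A morphism is a \emph{$G$-ghost} if it induces zero on $\Hom^*(G,-)$. An equality $\D=\Gen{G}{m}$ holds if and only if every composite of $m$ such ghosts vanishes \cite{Christensen}. So suppose that $f:E\to F$ is a nonzero composite of $n+1$ $G_X$-ghosts in $\D(X)$.

Let $R$ be the completed local ring of $S_L$ at the $L$-point given by $L_0\subseteq L$. It is a regular local $L_0$-algebra of dimension $e$ with residue field $L$. Since $L$ is formally smooth over $L_0$, there is an $L_0$-algebra section $L\to R$. Regarding $R$ as an $L$-algebra through this section, we have
\[
\cat X_L\times_{S_L}\Spec R\cong X\times_L\Spec R .
\]
Let $h$ be the projection of this scheme to $\cat X_L$. Then $h^*G_L=G_X\boxtimes R$.

Choose $\eta_1,\ldots,\eta_e\in\Ext^1_R(L,L)$ with nonzero product. By the K\"unneth formula, the map
\[
f\boxtimes(\eta_e\cdots\eta_1):E\boxtimes L\lto F\boxtimes L[e]
\]
is nonzero. Each $\eta_i$ is an $R$-ghost, so this map is a composite of $n+1+e$ ghosts for $h^*G_L$. By adjunction its image under $h_*$ is a composite of $n+1+e$ ghosts for $G_L$. This image is nonzero, because $h^*h_*$ is the identity on objects coming from the closed fibre. This contradicts \eqref{eq:rational}.

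Hence $\D(X)=\Gen{G_X}{n+1}$, and as before $\D^b(\coh X)$ has dimension $n$.

\end{document}
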